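\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\HH{\mathbb H}
\def\LL{\mathcal L}
\def\TT{\mathcal T}
\def\DD{\mathsf D}
\def\pp{\partial}
\def\om{\omega}
\def\g{\gamma}

\title[Harmonic measure for random networks]{The dimension of harmonic measure for random networks in negatively curved spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the harmonic measure of the simple random walk on the Poisson--Delaunay graph of a rank one symmetric space has smaller dimension than the boundary, at every intensity. In the hyperbolic plane this settles the singularity conjecture of Benjamini, Paquette and Pfeffer. We obtain the same dimension drop for percolation and random conductances on cocompact lattices, and for the circle packing of every ergodic unimodular hyperbolic triangulation whose degree has a finite second moment. The main tool is a formula for the derivative of the harmonic current in the conductances.
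\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results}

A random motion in a negatively curved space escapes to infinity. The law of its limit point, the harmonic measure, keeps a record of the geometry met along the way. For Brownian motion in a symmetric space, this law is the rotation invariant measure. When the geometry is less homogeneous, one expects it to concentrate on a set of smaller dimension than the boundary. This phenomenon is called \emph{dimension drop}.

The best known instances concern periodic geometries. Sullivan's conjecture predicts dimension drop on the universal cover of every closed negatively curved manifold which is not locally symmetric. For surfaces it was proved by Katok (\cite{Kat}) and Ledrappier (\cite{Le}). With this conjecture in view, Ledrappier and Shu (\cite{LS}) showed that the harmonic measure and the linear drift can be differentiated in the metric. The discrete counterpart is the singularity conjecture of Kaimanovich and Le Prince (\cite{KL}) for finitely supported random walks. It was recently proved for Fuchsian groups by Kosenko and Tiozzo (\cite{KT}) and by B\'enard (\cite{Be}); see Bogachev (\cite{Bo}) for higher dimensional lattices.

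What happens when the geometry is random and homogeneous only in law? For Galton--Watson trees, dimension drop is a theorem of Lyons, Pemantle and Peres (\cite{LPP}). The basic example in a continuous space is the Delaunay graph of a Poisson process. Benjamini, Paquette and Pfeffer (\cite{BPP}) showed that the walk on this graph in the hyperbolic plane has positive speed and converges to the boundary, and they conjectured that its harmonic measure is singular. Carrasco, Lessa and Paquette (\cite{CLP}) proved dimension drop in real hyperbolic spaces when the intensity is small, by estimating the entropy and the drift separately. At large intensity the walk resembles Brownian motion, and such estimates are not expected to detect the drop.

We fix some notation. Let $X$ be a rank one symmetric space of noncompact type, with maximal sectional curvature $-1$. Let $G$ be the identity component of its isometry group, and let $o\in X$. The boundary $\pp X$ carries the visual metric $d_\pp(\xi,\eta)=e^{-(\xi|\eta)_o}$ and the rotation invariant probability $\sigma$. Write $Q$ for the Hausdorff dimension of $\pp X$, so that $Q=d-1$ for $X=\HH^d$. A measure $\nu$ is \emph{exact dimensional} of dimension $\alpha$ if
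\[
\lim_{r\to0}\frac{\log\nu(B(\xi,r))}{\log r}=\alpha\quad\text{for $\nu$-a.e. }\xi .
\]
Since $\sigma$ is Ahlfors $Q$-regular, such a measure is singular to $\sigma$ when $\alpha<Q$.

Let $V$ be a Poisson process in $X$ of intensity $\lambda$. Call an open ball \emph{empty} if it contains no point of $V$. The \emph{Poisson--Delaunay graph} joins two points of $V$ if they lie on the boundary of an empty ball. Our main result is the following.

\begin{theo}\label{main}
For every $X$ and every $\lambda>0$ there is a constant $\alpha<Q$ such that, almost surely, the harmonic measure of the simple random walk started at any vertex of the Poisson--Delaunay graph is exact dimensional of dimension $\alpha$. In particular, it is singular to $\sigma$.
\end{theo}

The proof has two parts. Full dimension forces a certain boundary object to be deterministic, whereas its derivative under a local change of the geometry does not vanish. Both statements hold in a general setting, which we now describe.

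A \emph{network} $\om=(V,c)$ consists of a nonempty locally finite set $V\subset X$ and a symmetric function $c\geq0$ on $V\times V$, zero on the diagonal, with $0<\pi(x):=\sum_yc(x,y)<\infty$. Its edges are the pairs with $c(x,y)>0$, and its walk $(\g_n)$ jumps from $x$ to $y$ with probability $c(x,y)/\pi(x)$. Graphs are given unit conductances. We call $\om$ \emph{convergent} if, from every vertex $x$, the walk converges almost surely to a point of $\pp X$. The law of this point is the harmonic measure $\nu_x$. The two ends of the doubly infinite trajectories define a measure $J_\om$ on $\pp X\times\pp X$, the \emph{harmonic current} (see Section \ref{current}). We compare it with the $G$-invariant \emph{Liouville current}
\[
\LL=d_\pp(\eta,\xi)^{-2Q}\,\sigma(d\eta)\,\sigma(d\xi)\quad\text{on}\quad\pp^2X=\{(\eta,\xi):\eta\neq\xi\}.
\]

Let $B$ be the unit ball about $o$. A random network with $G$-invariant law is \emph{admissible} if the following hold.
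\begin{itemize}
\item[(H1)] $\E\sum_{x\in V\cap B}\sum_yc(x,y)(1+d(x,y))<\infty$.
\item[(H2)] Every $G$-invariant Borel function of $(\om,x)$, $x\in V$, which takes the same value at the two ends of each edge is almost surely constant.
\item[(H3)] The linear drift $\ell=\lim_n d(\g_0,\g_n)/n$ is positive.
\end{itemize}

\begin{theo}\label{rigid}
An admissible random network is almost surely convergent, and there is a constant $\alpha\leq Q$ such that almost surely all $\nu_x$ are exact dimensional of dimension $\alpha$. If $\alpha=Q$, there is a constant $\kappa>0$ such that $J_\om=\kappa\LL$ almost surely.
\end{theo}

The second part resembles the approach of Ledrappier and Shu. They realize the harmonic measures of a family of metrics as solutions of a linear equation on one fixed space, and they differentiate the equation. For a local change of a network, a finite dimensional space is enough, so none of their estimates is needed. The resulting derivative has a sign.

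\begin{theo}\label{diff}
Let $(V,c)$ and $(V',c')$ be convergent networks with $V\subset V'$. Extend $c$ by zero, and assume that $b=c'-c$ vanishes outside $F\times F$ for a finite set $F\subset V'$. Put $c_t=c+tb$.
\begin{itemize}
\item[i)] For $0<t\leq1$, the network $(V',c_t)$ is convergent. For $x\in V$, its harmonic measure $\nu_x^t$ is real analytic in $t\in[0,1]$, in the total variation norm.
\item[ii)] Its harmonic current is $J^\circ+J_F^t$, where $J^\circ$ does not depend on $t$, and $J_F^t$ is a finite measure, real analytic in $t\in[0,1]$. For $0<t\leq1$,
\begin{equation}\label{deriv}
\frac{d}{dt}J_F^t=-\sum_{\{x,y\}}b(x,y)\,(\nu_x^t-\nu_y^t)\otimes(\nu_x^t-\nu_y^t).
\end{equation}
\end{itemize}
\end{theo}

Adding points to a Poisson process changes its law in an absolutely continuous way. It also destroys some Delaunay edges, but we show that the points can be placed so that the quadratic form defined by $b$ is nonnegative. Theorems \ref{rigid} and \ref{diff} then give Theorem \ref{main}. They also give the following.

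\begin{theo}\label{lattice}
Let $\Gamma<G$ be a cocompact lattice, identified with a free orbit in $X$. The harmonic measures are almost surely exact dimensional, of a constant dimension $\alpha<Q$, in each of the following cases.
\begin{itemize}
\item[i)] The network is the union of the infinite clusters of Bernoulli bond percolation on a locally finite Cayley graph of $\Gamma$, with $p_c<p<1$.
\item[ii)] The conductances are $c(x,y)=\mu(x^{-1}y)U_{\{x,y\}}$. Here $\mu$ is a symmetric generating probability on $\Gamma\setminus\{e\}$ with finite first moment, and the $U_{\{x,y\}}$ are i.i.d., not constant, and bounded away from $0$ and $\infty$.
\end{itemize}
\end{theo}

In case i), dimension drop was obtained for certain hyperbolic tilings in \cite{CLP}, and Sakamoto (\cite{Sa}) proved that the dimension is continuous in $p$. In case ii), the randomness cannot be omitted: the discretization of Brownian motion provides symmetric measures $\mu$ with absolutely continuous harmonic measure (see \cite{BL}). Any amount of disorder destroys this property.

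In the hyperbolic plane, local changes are not needed if the edges are not too numerous.

\begin{theo}\label{plane}
Let $\om$ be an admissible random network in $\HH^2$ such that
\begin{equation}\label{length}
\E\sum_{x\in V\cap B}\ \sum_{y:\,c(x,y)>0}d(x,y)<\infty .
\end{equation}
Then $\alpha<1$.
\end{theo}

For periodic networks, singularity is the theorem of \cite{KT,Be}, and we claim no priority for the idea of testing the Liouville current along a geodesic. The extension to random networks applies to the triangulations studied by Angel, Hutchcroft, Nachmias and Ray (\cite{AHNR}).

\begin{cor}\label{packing}
Consider an ergodic unimodular random triangulation of the oriented plane, simple and one-ended, whose root degree has mean greater than $6$ and finite second moment. In its circle packing in the unit disc, the exit measure of the simple random walk is almost surely exact dimensional, of a constant dimension less than $1$.
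\end{cor}

Our arguments give no numerical bound on the drop, and they do not address Sullivan's conjecture for closed manifolds.

Section 2 contains preliminaries. In Section 3 we deduce Theorems \ref{main} and \ref{lattice} from Theorems \ref{diff} and \ref{rigid}, which are proved in Sections 4 and 5 respectively. Section 6 treats the hyperbolic plane.

\section{Preliminaries}

\subsection{The boundary and the horospherical group}\label{geometry}
We recall some standard facts. Fix distinct points $\xi^-,\xi^+\in\pp X$ joined by a geodesic through $o$. The group $G$ is unimodular and transitive on $\pp^2X$. The stabilizer of $(\xi^-,\xi^+)$ is $MA$, where $M$ is compact and $A$ translates along the geodesic. Let $N$ be the horospherical group fixing $\xi^-$. In suitable coordinates, $N=\R^{k_1}\times\R^{k_2}$ with
\[
(v,s)(v',s')=(v+v',\,s+s'+\beta(v,v')),
\]
where $\beta$ is bilinear with integer coefficients and $Q=k_1+2k_2$. The dilation $\DD(v,s)=(2v,4s)$ has the form $\DD n=a^{-1}na$ for some $a\in A$.

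We give $N$ a left invariant metric which is doubled by $\DD$. For $g\in G$, the map $n\mapsto gn\xi^+$ is a locally bi-Lipschitz bijection from $N$ to $\pp X\setminus\{g\xi^-\}$. It sends Haar measure to a multiple of $d_\pp(g\xi^-,\cdot)^{-2Q}\sigma$.

We also use the \emph{mass transport principle}: if $m$ is the expectation of an equivariant random measure on $X\times X$, then $m(B\times X)=m(X\times B)$. To see this, integrate $1_B(x)1_B(gy)$ over $g\in G$ and $(x,y)$, and use the invariance of $m$ and the unimodularity of $G$.

\subsection{Trajectories and the linear drift}
For a network $\om$, let $W_\om$ be the following measure on $V^\Z$. The point $\g_0$ has mass function $\pi$, and, given $\g_0$, the sequences $(\g_n)_{n\geq0}$ and $(\g_{-n})_{n\geq0}$ are independent walks. By reversibility, $W_\om$ is invariant under the shift $\tau$ and under time reversal.

Let $\om$ be admissible. For $G$-invariant functions $\Phi(\om,\g)$, the formula
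\[
\widehat\E\,\Phi=\mathrm{Const}\cdot\E\int1_B(\g_0)\,\Phi(\om,\g)\,W_\om(d\g)
\]
defines a probability, by (H1). It is $\tau$-invariant by mass transport. It is ergodic by (H2). Indeed, as for any stationary Markov chain, a shift invariant function is measurable with respect to both the past and the future, and hence depends only on $(\om,\g_0)$; compare \cite[Section 4]{AL}. By Kingman's theorem, the drift $\ell$ exists and is constant.

\begin{lem}\label{ends}
Almost surely, $\om$ is convergent, and the ends $\g_{-\infty},\g_{+\infty}$ of $W_\om$-almost every trajectory are distinct. Moreover, each component of $\om$ has an edge $\{x,y\}$ with $\nu_x\neq\nu_y$.
\end{lem}
\begin{proof}
The ergodic theorem gives $d(\g_n,\g_{n+1})=o(n)$. Hence the Gromov products based at $\g_0$ satisfy $(\g_n|\g_{n+1})=\ell n+o(n)$. By hyperbolicity, $\g_n$ converges to a boundary point and $(\g_n|\g_{+\infty})\geq\ell n-o(n)$. The same holds in negative time. On the event $\g_{-\infty}=\g_{+\infty}$ we therefore have $d(\g_{-n},\g_n)=o(n)$. But $d(\g_{-n},\g_n)/2n\to\ell>0$ in probability, by stationarity. So this event is null, and the $\nu_x$ have no atoms.

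Suppose $\nu_x=\nu$ throughout a component. For every Borel set $E$, martingale convergence gives $\nu(E)=\nu_{\g_n}(E)\to1_E(\g_{+\infty})$. Then $\nu$ is a Dirac mass, a contradiction.
\end{proof}

\subsection{The harmonic current}\label{current}
Let $\om$ be convergent. Choose $\chi\geq0$ with $\sum_{n\in\Z}\chi(\tau^n\g)=1$ for $W_\om$-a.e.\ $\g$. For instance, $\chi$ may indicate that $0$ is the first time at which $d(o,\g_n)$ is minimal. Define
\[
J_\om(E)=\int1_E(\g_{-\infty},\g_{+\infty})\,\chi(\g)\,W_\om(d\g).
\]
By shift invariance, this does not depend on $\chi$. It follows that $J_\om$ is symmetric and that $J_{g\om}=g_*J_\om$. Its null sets are those of the image of $W_\om$ under the endpoint map. The construction is classical: $J_\om$ is the analogue of the Na\"{\i}m current used by Kaimanovich (\cite{Ka}), and it is the image of the intensity measure of random interlacements (\cite{Te}).

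For a finite set $F\subset V$ and $x\in F$, put
\begin{equation}\label{escape}
e_x^F(\cdot)=\sum_{y\notin F}c(x,y)\,\P_y\bigl(\g\text{ never visits }F,\ \g_{+\infty}\in\cdot\bigr).
\end{equation}
On the trajectories which visit $F$, we may let $\chi$ indicate that $0$ is the time of the first visit. This gives
\begin{equation}\label{split}
J_\om=J^\circ+\sum_{x\in F}e_x^F\otimes\nu_x,
\end{equation}
where $J^\circ$ is the contribution of the trajectories which avoid $F$.

For admissible $\om$, the current does not charge the diagonal, by Lemma \ref{ends}. We lift it from $\pp^2X=G/MA$ to a measure $\widetilde J_\om$ on $G$, using Haar measure on $MA$.

\begin{lem}\label{radon}
If $\om$ is admissible, then $\E\widetilde J_\om$ is a Haar measure on $G$. In particular, $J_\om$ is almost surely a Radon measure on $\pp^2X$.
\end{lem}
\begin{proof}
The measure $\E\widetilde J_\om$ is nonzero and left invariant, so we only need to prove that it is locally finite. Up to a constant, the projection of $\widetilde J_\om$ to $X$ is the $J_\om$-integral of arc length on geodesics.

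Project a trajectory $\g$ to the geodesic joining its ends, and let $I_n(\g)$ be the segment between the projections of $\g_n$ and $\g_{n+1}$. These segments cover the geodesic, and $I_n$ has length at most $d(\g_n,\g_{n+1})$. Consider the measure
\[
\int\delta_{\g_0}\otimes\mathrm{length}|_{I_0(\g)}\ W_\om(d\g)
\]
on $X\times X$. Its first marginal has finite intensity by (H1). Inserting $\sum_n\chi\circ\tau^n=1$ and shifting, we see that its second marginal dominates the $J_\om$-integral of arc length. We conclude by mass transport.
\end{proof}

\section{Dimension drop}

In this section we assume Theorems \ref{rigid} and \ref{diff}.

\subsection{Local changes which move the current}

\begin{lem}\label{move}
In the setting of Theorem \ref{diff}, suppose that the two networks have the same current, and that it is a Radon measure on $\pp^2X$ with no mass on the diagonal. Suppose also that, for some $x,y\in V$ and $\varepsilon>0$,
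\begin{equation}\label{positive}
\sum_{\{z,z'\}}b(z,z')\,(u(z)-u(z'))^2\geq\varepsilon\,(u(x)-u(y))^2\quad\text{for all }u:V'\to\R .
\end{equation}
Then $\nu_x^t=\nu_y^t$ for all $t\in[0,1]$.
\end{lem}
\begin{proof}
The measure $J^\circ$ is finite on compact subsets of $\pp^2X$, so it can be cancelled, and $J_F^0=J_F^1$. For $f\in C(\pp X)$, formula \eqref{deriv} and \eqref{positive} give
\[
0=(J_F^0-J_F^1)(f\otimes f)\geq\varepsilon\int_0^1\bigl(\nu_x^t(f)-\nu_y^t(f)\bigr)^2dt .
\]
The integrand is continuous on $[0,1]$, so it vanishes.
\end{proof}

\subsection{The Poisson--Delaunay graph}
A \emph{witness} for an edge is a closed ball which has the two endpoints on its boundary and contains no other vertex.

\begin{lem}\label{delaunay}
The Poisson--Delaunay graph is admissible. Almost surely, the empty balls meeting any given bounded set have bounded radii, and every edge has infinitely many witnesses.
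\end{lem}
\begin{proof}
Let $\rho$ be the supremum of the radii of the empty balls meeting $B$. If $\rho>R>1$, there is an empty ball of radius $R-1$ centered at a point of a fixed $1$-net of $B(o,R+1)$. Hence
\[
\P(\rho>R)\leq Ce^{CR}\exp\bigl(-\lambda\operatorname{vol}B(o,R-1)\bigr).
\]
This proves the assertion on empty balls. The sum in (H1) is at most $(1+2\rho)\,|V\cap B(o,2\rho+1)|^2$, which is integrable by the same bound and the Cauchy--Schwarz inequality. The graph is connected, because the Voronoi cells form a locally finite closed cover of $X$. So (H2) follows from the ergodicity of the Poisson process. Property (H3) is Paquette's theorem that this walk has positive speed in the metric of $X$ (\cite{Pa}; see \cite{BPP} for $\HH^2$).

For $k\geq1$, consider the map $(z,r,u_0,\dots,u_k)\mapsto(\exp_zru_i)_i\in X^{k+1}$, where $r>0$ and the $u_i$ are unit vectors at $z$. It is a submersion exactly where the $u_i$ are affinely independent. By Sard's theorem, almost surely, whenever vertices $x_0,\dots,x_k$ lie on a sphere, their directions from its center are affinely independent. The map $(z,r)\mapsto(d(z,x_i)-r)_i$ is then a submersion at that sphere. So an empty ball can be moved slightly, keeping two chosen vertices on its boundary and leaving all the others outside. The resulting witnesses form a manifold of dimension $\dim X-1\geq1$.
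\end{proof}

\begin{lem}\label{insert}
Let $V$ have the almost sure properties of Lemma \ref{delaunay}, and let $x\in V$ have degree $k$. There is a nonempty open set of tuples
\[
S=(s_{y,i}:\ y\sim x,\ i=1,2,3)\in X^{3k}
\]
of distinct points for which the Delaunay graph of $V\cup S$ has the following properties.
\begin{itemize}
\item[i)] It contains every edge of the graph of $V$ which is not incident to $x$.
\item[ii)] It contains the edges $\{x,s_{y,i}\}$ and $\{s_{y,i},y\}$ for all $y\sim x$ and all $i$.
\item[iii)] It differs from the graph of $V$ in finitely many edges.
\end{itemize}
\end{lem}
\begin{proof}
Choose a witness for each edge not incident to $x$. These closed balls do not contain $x$, and only finitely many of them meet $B(x,1)$. So they all miss a neighborhood of $x$, and i) holds whenever $S$ lies in this neighborhood. An empty ball for $V\cup S$ is empty for $V$. Thus every new edge is incident to $S$ and has bounded length, which gives iii).

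For each $y\sim x$, choose three witnesses $B_{y,i}$ of $\{x,y\}$, and let $u_{y,i}$ be the unit vector at $x$ pointing to the center of $B_{y,i}$. These $3k$ vectors are distinct. Indeed, of two distinct balls with the same inward normal at $x$, the smaller lies in the interior of the larger except for the point $x$, so they cannot both be witnesses. Put
\[
s_{y,i}=\exp_x(\varepsilon u_{y,i}),\qquad\varepsilon>0\text{ small}.
\]
The closed ball with diameter $[x,s_{y,i}]$ lies in $\overline{B(x,\varepsilon)}$ and meets its boundary only at $s_{y,i}$. It is therefore a witness for $\{x,s_{y,i}\}$.

Now fix $(y,i)$ and write $u=u_{y,i}$. Let $z$ and $r$ be the center and the radius of $B_{y,i}$. Let $z_h$ be the point of $[z,y]$ at distance $h$ from $z$. For small $h>0$, the closed ball $B^h$ of center $z_h$ and radius $r-h$ has $y$ on its boundary and contains no other point of $V$. For a unit vector $u'$ at $x$, the first variation formula gives
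\[
d(\exp_x\varepsilon u',z_h)-(r-h)=-\varepsilon\langle u,u'\rangle+qh+O(\varepsilon^2+h^2),
\]
where $q=1-\cos\angle_z(x,y)>0$. Choose $h=\varepsilon/q+O(\varepsilon^2)$ so that the left side vanishes for $u'=u$. For the other chosen directions $u'$, it then equals $\varepsilon(1-\langle u,u'\rangle)+O(\varepsilon^2)>0$. Hence $B^h$ is a witness for $\{s_{y,i},y\}$.

Finally, a witness can be adjusted to follow a small motion of its two endpoints, by the submersion property used in Lemma \ref{delaunay}. So ii) persists on a neighborhood of this tuple.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\alpha=Q$. By Theorem \ref{rigid}, the graph is almost surely convergent with current $\kappa\LL$. By the Mecke formula, for almost every $V$, the same is true for $V\cup S$, for every $m$ and Lebesgue-almost every $S\in X^m$.

Fix such a $V$. By Lemma \ref{ends}, there is an edge $\{x,y_0\}$ with $\nu_x\neq\nu_{y_0}$. Take a typical $S$ in the open set of Lemma \ref{insert}, and let $b$ be the change in the conductances. Only edges at $x$ can be lost, and each of them is accompanied by three new paths of length two. Since $r^2+s^2\geq\frac12(r+s)^2$,
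\[
\sum_{\{z,z'\}}b(z,z')(u(z)-u(z'))^2\geq\Bigl(\frac32-1\Bigr)\sum_{y\sim x}(u(x)-u(y))^2
\]
for every $u$. Lemma \ref{move} gives $\nu_x=\nu_{y_0}$, a contradiction.
\end{proof}

By the Mecke formula, the theorem also holds when a vertex is added at $o$.

\subsection{Networks on lattices}
\begin{proof}[Proof of Theorem \ref{lattice}]
The law of $\om$ is $\Gamma$-invariant. We make it $G$-invariant by applying an independent random $g$, uniformly distributed in a fundamental domain for $G/\Gamma$. Property (H1) is clear in both cases.

In case i), property (H2) follows from the indistinguishability of infinite clusters (Lyons and Schramm, \cite{LSc}). Property (H3) follows from the positivity of the speed on infinite Bernoulli clusters in nonamenable Cayley graphs (\cite[Theorem 4.4]{BLS}).

In case ii), the network is connected, so (H2) follows from the ergodicity of the Bernoulli shift. The conductances are comparable to those of $\mu$, so the isoperimetric constant is positive and the transition probabilities decay at a uniform exponential rate. Since $\Gamma$ has at most exponential growth, (H3) holds.

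Suppose that $\alpha=Q$. As $\LL$ is $G$-invariant, $J_\om=\kappa\LL$ almost surely. This remains true after deleting any given edge in case i), because $p<1$. It remains true after resampling any given variable $U_{\{x,y\}}$ in case ii).

By Lemma \ref{ends}, some edge $\{x,y\}$ has $\nu_x\neq\nu_y$. In case i), its deletion creates no finite cluster: otherwise the walk from one endpoint would have to visit the other, and $\nu_x=\nu_y$. In case ii), resampling changes its conductance with positive probability. In both cases we obtain two networks with the same vertices and the same current, which differ only in the conductance of $\{x,y\}$. Taking $c$ to be the smaller of the two, we contradict Lemma \ref{move}.
\end{proof}

\section{The derivative of the harmonic current}

\begin{proof}[Proof of Theorem \ref{diff}]
The new vertices $S=V'\setminus V$ belong to $F$, and all their edges lie in $F\times F$. The transition probabilities from points outside $F$ do not depend on $t$. Hence neither do the measures $e_x=e_x^F$ of \eqref{escape}, nor the numbers
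\[
q(x,x')=\sum_{y\notin F}c(x,y)\,\P_y(\g\text{ visits }F,\text{ first at }x'),\qquad x,x'\in F .
\]
By reversibility, $q$ is symmetric. Write $|e_x|$ for the total mass of $e_x$, and let $L_t$ be the symmetric operator on $\R^F$ with
\[
\langle L_tu,u\rangle=\sum_{x\in F}|e_x|\,u(x)^2+\sum_{\{x,x'\}\subset F}(q+c_t)(x,x')\,(u(x)-u(x'))^2 .
\]

The successive visits of the walk to $F$ form a Markov chain with conductances $q+c_t$ and killing weights $|e_x|$. This chain is almost surely killed, from every starting point, exactly when $L_t$ is positive definite. Thus $L_1$ is positive definite, and so is $L_0$ on $\R^{F\cap V}$. The rows and columns of $L_0$ indexed by $S$ are zero. For $t>0$ we have $L_t=(1-t)L_0+tL_1\geq tL_1$, so the walk visits $F$ finitely often. Since the paths which avoid $F$ converge, $(V',c_t)$ is convergent.

Conditioning on the first return to $F$, we get
\begin{equation}\label{linear}
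L_t\nu^t=e,\qquad\text{where }\nu^t=(\nu_x^t)_{x\in F},\quad e=(e_x)_{x\in F}.
\end{equation}
So all the $\nu_x^t$, $x\in F$, lie in the fixed finite dimensional space spanned by the $e_x$. They are analytic for $0<t\leq1$.

To include $t=0$, we eliminate the unknowns indexed by $S$, for which $e_x=0$. The resulting matrix on $F\cap V$ is $(1-t)L_0+tL_1'$, where $L_1'$ is the Schur complement of the $S$-block in $L_1$. It is positive definite on all of $[0,1]$. This proves i) for $x\in F\cap V$. For $x\notin F$, condition on the first visit to $F$.

In the decomposition \eqref{split}, the term $J^\circ$ involves only trajectories which avoid $F$, so it does not depend on $t$. The other term is $J_F^t=\sum_{x\in F\cap V}e_x\otimes\nu_x^t$, which is analytic on $[0,1]$. Differentiating \eqref{linear} gives $L_t\dot\nu^t=-\dot L\nu^t$. Using \eqref{linear} again and the symmetry of $L_t$, we obtain
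\[
\dot J_F^t=\sum_{x\in F}(L_t\nu^t)_x\otimes\dot\nu_x^t
=\sum_{x\in F}\nu_x^t\otimes(L_t\dot\nu^t)_x
=-\sum_{x\in F}\nu_x^t\otimes(\dot L\nu^t)_x .
\]
Since $\dot L$ is the Laplacian of the weights $b$, this is \eqref{deriv}.
\end{proof}

\section{Networks with full dimension}

We now prove Theorem \ref{rigid}. It is an instance of the principle that maximal entropy implies horospherical invariance, due to Ledrappier and Strelcyn (\cite{LSt}) and, for homogeneous spaces, to Margulis and Tomanov (\cite{MT}). Our space of networks is not a homogeneous space, so we give a direct proof, using the local entropy averages of Hochman and Shmerkin (\cite{HS}).

\subsection{Tiles}
We use the self-similar tilings of Strichartz (\cite{St}). Let $\Lambda=\Z^{k_1}\times\Z^{k_2}$, a lattice in $N$. Write $[\,\cdot\,]$ and $\{\cdot\}$ for the coordinatewise integer and fractional parts. By the contraction principle, the equation
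\[
4\varphi(v)=\varphi(\{2v\})+\beta([2v],\{2v\})
\]
has a bounded Borel solution on $[0,1)^{k_1}$. Put
\[
T=\{(v,s):\ v\in[0,1)^{k_1},\ s-\varphi(v)\in[0,1)^{k_2}\}.
\]
The left translates of $T$ by $\Lambda$ partition $N$. By the equation for $\varphi$, the set $\DD T$ is the disjoint union of the $2^Q$ translates of $T$ by $\{0,1\}^{k_1}\times\{0,1,2,3\}^{k_2}$.

The partitions $\TT_j=\DD^{-j}\{lT:l\in\Lambda\}$, $j\geq0$, are therefore nested and $\Lambda$-invariant. Each tile has $2^Q$ children, and the tiles of $\TT_j$ have diameter $O(2^{-j})$. For $u\in N/\Lambda$, let $T_j^u(n)$ be the tile of $u\TT_j$ containing $n$. Left translations and $\DD$ preserve the Haar probability $du$ on $N/\Lambda$.

For a Radon measure $\theta$ on $N$, let $H_j^u(\theta,n)$ be the Shannon entropy of the distribution of the mass of $T_j^u(n)$ among its children. We set it equal to zero if this mass is zero. Thus $0\leq H_j^u\leq Q\log2$.

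\begin{lem}\label{averages}
Fix $\theta$ and $u$. For $\theta$-a.e.\ $n$, as $k\to\infty$,
\[
-\log\theta(B(n,2^{-k}))=-\log\theta(T_k^u(n))+o(k)=\sum_{j<k}H_j^u(\theta,n)+o(k).
\]
If $\theta$ is exact dimensional of dimension $\alpha$, then so is every nonzero Radon measure $\nu\ll\theta$.
\end{lem}
\begin{proof}
Restrict $\theta$ to a tile of $u\TT_0$ and normalize it. Given $T_j^u(n)$, the variable $-\log\bigl(\theta(T_{j+1}^u(n))/\theta(T_j^u(n))\bigr)$ has mean $H_j^u$ and a uniformly bounded second moment. The second equality follows from the law of large numbers for martingales.

For a tile $T'$ of level $k$, let $T'^*$ be its $2^{-k}$-neighborhood. These neighborhoods have bounded overlap. So, in a bounded region, the tiles with $\theta(T')<k^{-2}\theta(T'^*)$ have total mass $O(k^{-2})$. By the Borel--Cantelli lemma, eventually
\[
k^{-2}\theta(B(n,2^{-k}))\leq\theta(T_k^u(n))\leq\theta(B(n,C2^{-k})).
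\]
Applying this at level $k$ and at level $k+k_0$, where $2^{k_0}\geq C$, compares balls with tiles. The increments $\log\bigl(\theta(T_k^u(n))/\theta(T_{k+1}^u(n))\bigr)$ are $o(k)$ by the second equality, since $H_j^u$ is bounded. This proves the first equality.

Finally, $\nu(T_k^u(n))/\theta(T_k^u(n))$ has a positive finite limit $\nu$-a.e., by martingale convergence.
\end{proof}

\subsection{The network seen from a typical geodesic}
Define a measure $\mathbf m$ on the space of networks by
\[
\int\Phi\,d\mathbf m=\E\int_G\psi(g)\,\Phi(g^{-1}\om)\,\widetilde J_\om(dg),
\]
where $\psi\geq0$ has Haar integral one. By the $G$-invariance of the law of $\om$, this does not depend on $\psi$. By Lemma \ref{radon}, we can normalize $\mathbf m$ to be a probability. Since $\widetilde J_\om$ is right $A$-invariant and $G$ is unimodular, $\mathbf m$ is $A$-invariant. A set of networks is $\mathbf m$-conull if and only if it contains $g^{-1}\om$ for almost every $\om$ and $\widetilde J_\om$-a.e.\ $g$.

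Disintegrate $J_\om$ over its first coordinate. This gives Radon measures $J_\om^\eta$ on $\pp X\setminus\{\eta\}$, defined up to positive factors. They are essentially equivariant, so by \cite[Proposition B.5]{Z} we may take them to be strictly equivariant on an invariant conull set. Let $\theta_\om$ be the pullback of $J_\om^{\xi^-}$ by $n\mapsto n\xi^+$. Then $\theta_{g^{-1}\om}$ is the pullback of $J_\om^{g\xi^-}$ by $n\mapsto gn\xi^+$. Up to positive factors,
\begin{equation}\label{covariance}
\theta_{n^{-1}\om}=(n^{-1})_*\theta_\om,\qquad\theta_{a^{-1}\om}=\DD_*\theta_\om,
\end{equation}
where $n\in N$ acts by left translation and $a$ is as in Section \ref{geometry}.

Let $\eta=g\xi^-$ and $\theta=\theta_{g^{-1}\om}$. The conditional measure of $\widetilde J_\om$ above $\eta$ is the image of $\theta\otimes\mathrm{Haar}$ under $(n,m)\mapsto gnm$, $m\in MA$. We have $gnm=(gm)(m^{-1}nm)$. So Fubini's theorem shows that a property is $\mathbf m$-almost sure if and only if the following is true:
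\begin{itemize}
\item[($*$)] for almost every $\om$ and $\eta$, and for a fixed $g$ with $g\xi^-=\eta$, the property holds at $(gmn)^{-1}\om$ for Haar-a.e.\ $m\in MA$ and $\theta_{(gm)^{-1}\om}$-a.e.\ $n$.
\end{itemize}

\subsection{Proof of Theorem \ref{rigid}}
Convergence was proved in Lemma \ref{ends}. The map $\mathcal S(\om,u)=(a^{-1}\om,\DD u)$ preserves $\mathbf m\otimes du$. Put $H(\om,u)=H_0^u(\theta_\om,e)$, where $e$ is the identity of $N$. By \eqref{covariance},
\begin{equation}\label{zoom}
H_j^u(\theta_\om,n)=H\bigl(\mathcal S^j(n^{-1}\om,n^{-1}u)\bigr).
\end{equation}
Let $\overline H$ be the limit of the Birkhoff averages of $H$. If $u$ is uniform, so is $n^{-1}u$. Hence ($*$), \eqref{zoom} and Lemma \ref{averages} show that, for $\mathbf m\otimes du$-a.e.\ $(\om,u)$, the local dimension of $\theta_\om$ at $e$ exists and equals $\overline H(\om,u)/\log2$.

In particular, the local dimension of $J_\om^\eta$ at $\xi$ exists for $J_\om$-a.e.\ $(\eta,\xi)$. Evaluated at $(\g_{-\infty},\g_{+\infty})$, it is a function of $(\om,\g)$ which is invariant under $G$ and under the shift. By ergodicity it is a constant $\alpha$, and
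\begin{equation}\label{formula}
\alpha\log2=\int H\,d\mathbf m\,du\leq Q\log2 .
\end{equation}

For a vertex $x$, formula \eqref{split} with $F=\{x\}$ gives $J_\om\geq e_x^F\otimes\nu_x$, and $e_x^F\neq0$ by transience. Hence $\nu_x\ll J_\om^\eta$ for $e_x^F$-a.e.\ $\eta$. By Lemma \ref{averages}, $\nu_x$ is exact dimensional of dimension $\alpha$.

Now suppose that $\alpha=Q$. By \eqref{formula}, $H\circ\mathcal S^j=Q\log2$ almost everywhere, for all $j\geq0$. Let $\theta=\theta_{(gm)^{-1}\om}$ be typical in the sense of ($*$). By \eqref{zoom}, for almost every $u$, every tile of positive $\theta$-mass divides its mass equally among its children. So $\theta$ is a multiple of Haar measure on each tile of $u\TT_0$.

Thus $\theta$ has a density, which is essentially constant on the tiles of $u\TT_0$ for almost every $u$. Two sufficiently close points $n,n'$ lie in a common tile for a set of $u$ of positive measure, because $nT^{-1}\cap n'T^{-1}$ then has positive Haar measure. Since $N$ is connected, the density is essentially constant.

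We have shown that $J_\om^\eta$ is a multiple of $d_\pp(\eta,\cdot)^{-2Q}\sigma$. Therefore $J_\om=d_\pp^{-2Q}\,\sigma'\otimes\sigma$ for some measure $\sigma'$, which is finite because $J_\om$ is Radon. As $J_\om$ is symmetric, $\sigma'=\kappa(\om)\sigma$. The positive number $\kappa(\om)$ is $G$-invariant, so it is constant by (H2). \qed

\section{The hyperbolic plane}

In \eqref{deriv}, each modified edge contributes a kernel of rank one. Similarly, the part of the current which crosses a geodesic is a sum of kernels of rank one, indexed by the edges which cross it. Under \eqref{length}, there are too few such edges to produce the Liouville current.

\begin{proof}[Proof of Theorem \ref{plane}]
Suppose that $\alpha=1$. We work in the upper half-plane. By Theorem \ref{rigid}, almost surely $J_\om=\kappa\,d\eta\,d\xi/(\xi-\eta)^2$ for some constant $\kappa>0$. On $\{\eta<0<\xi\}$, write $\eta=-e^r$ and $\xi=e^s$. The current becomes $\kappa\,k(s-r)\,dr\,ds$, where
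\[
k(s)=\frac1{4\cosh^2(s/2)},\qquad\widehat k(\zeta)=\frac{\pi\zeta}{\sinh\pi\zeta}>0 .
\]

Draw the edges as geodesic segments. Almost surely no vertex lies on the imaginary axis. Let $\mathcal C$ be the set of edges $(x,y)$ with $x$ to the left of this axis and $y$ to the right, and let $ie^{t(x,y)}$ be the crossing point. The numbers $t(x,y)$ form a stationary point process on $\R$. By Crofton's formula and mass transport, its intensity $\iota$ is a constant multiple of \eqref{length}, so it is finite.

A trajectory with $\g_{-\infty}<0<\g_{+\infty}$ has a first visit to the right half-plane. Let $\chi$ indicate that this visit occurs at time $1$. We obtain
\begin{equation}\label{cut}
\kappa\,k(s-r)\,dr\,ds=\sum_{(x,y)\in\mathcal C}e_{xy}(dr)\,\nu_y(ds).
\end{equation}
Here $e_{xy}=c(x,y)\,\P_x(\g\text{ stays to the left},\ \g_{+\infty}\in\cdot)$, and the two factors are restricted to the negative and positive half-lines respectively. All terms are nonnegative, so each has a bounded density, which is a kernel of rank at most one.

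For an integer $R$, let $K_R$ be the operator on $L^2[0,R]$ with kernel $\kappa k(s-r)$. Let $K_R'$ be the operator given by the terms of \eqref{cut} with $t(x,y)\in[0,R]$. Its rank is at most the number $n_R$ of these terms, and $\E n_R=\iota R$.

We first bound $K_R-K_R'$ from above. The measure
\[
\E\sum_{(x,y)\in\mathcal C}|e_{xy}|\ \delta_{t(x,y)}(dt)\,\nu_y(ds)
\]
on $\R^2$ is invariant under diagonal translations. Its $s$-marginal is $\kappa\,ds$, because $\int k=1$. So it is the image of $\kappa\,ds\otimes\vartheta(dv)$ under $t=s+v$, for some probability $\vartheta$. The mass that it gives to $\{s\in[0,R],\ t\notin[0,R]\}$ is
\[
\kappa\int\min(|v|,R)\,\vartheta(dv)=o(R).
\]
This bounds the expected integral of the kernel of $K_R-K_R'$. Since that kernel takes values in $[0,\kappa/4]$, the Hilbert--Schmidt norm satisfies
\begin{equation}\label{upper}
\E\|K_R-K_R'\|_{\rm HS}^2=o(R).
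\end{equation}

For a lower bound, fix an integer $m>\iota$. Consider the $mR$-dimensional space of functions on $[0,R]$ which are constant on each interval $[j/m,(j+1)/m)$. The Fourier transform of such a function $f$ is a $2\pi m$-periodic function times $\sin(\zeta/2m)/(\zeta/2m)$. So at least the proportion $4/\pi^2$ of $\|\widehat f\|_2^2$ is carried by $[-\pi m,\pi m]$. Hence
\[
\langle K_Rf,f\rangle\geq\varepsilon\|f\|_2^2,\qquad\varepsilon=\frac{4\kappa}{\pi^2}\min_{|\zeta|\leq\pi m}\widehat k(\zeta)>0 .
\]
The operator $K_R'$ vanishes on a subspace of this space of dimension at least $mR-n_R$. It follows that
\[
\E\|K_R-K_R'\|_{\rm HS}^2\geq\varepsilon^2(m-\iota)R,
\]
which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{packing}]
We use the following results of \cite{AHNR}. Under our assumptions, the triangulation almost surely has a circle packing whose carrier is the disc. The walk on the hyperbolic centers of the circles has positive hyperbolic speed, and it converges to the same boundary point as the walk on the Euclidean centers. The packing is unique up to $G$ (\cite{HeS}).

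Place the hyperbolic center of the root circle at $o$ and apply a uniform rotation. By uniqueness, a $G$-invariant function of the embedded network with two marked vertices depends only on the doubly rooted triangulation. So unimodularity is exactly Mecke's condition for this law to be the Palm version of a $G$-invariant $\sigma$-finite measure on networks (see \cite{La}).

The geodesic triangles of the packing tile $\HH^2$. By the Palm inversion formula, the total mass of the invariant measure is one third of the expected total area of the triangles at the root. Each triangle has area less than $\pi$, so this mass is finite, and we normalize it to one. Ergodicity gives (H2), and positive speed gives (H3).

The disc of a vertex $x$, of hyperbolic radius $r_x$, lies in the union of the triangles at $x$. Hence $2\pi(\cosh r_x-1)\leq\pi\deg x$, and $r_x\leq\log(\deg x+2)$. By mass transport, at the root $x$,
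\[
\E\sum_{y\sim x}d(x,y)=\E\sum_{y\sim x}(r_x+r_y)=2\,\E[r_x\deg x]<\infty .
\]
This gives (H1) and \eqref{length}, and Theorem \ref{plane} applies.
\end{proof}

\end{document}
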